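\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\A{\mathcal{A}}
\newcommand\LL{\mathcal{L}}
\newcommand\FF{\mathcal{F}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator{\slope}{slope}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thmx}{Theorem}
\renewcommand\thethmx{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remarkx}{Remark}
\renewcommand\theremarkx{\Alph{remarkx}}
\numberwithin{equation}{section}

\begin{document}

\title{Stationary Lipschitz Graphs near Planes of Arbitrary Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
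We study Lipschitz $Q$-valued functions $u$ whose graphs are stationary integral varifolds. The multiplicity, dimension and codimension are arbitrary, and nothing is assumed about the singular set. If the slopes of the sheets are below a threshold $L_0(n,k,Q)>0$, we prove that $\|Du\|_{L^p(B_{1/2})}\le C_p\|u\|_{L^2(B_1)}$ for every $p<\infty$. We also prove that coarse blow-ups of such graphs converge without loss of energy and satisfy the Lipschitz estimate, and that those which are homogeneous of degree one are polyhedral.

These results rest on a theorem for the linearised problem. A Dirichlet-stationary multi-valued function with H\"older exponent close enough to $1$ is Lipschitz, and its energy density is subharmonic, even though its gradient may jump.

Finally, we construct examples in $\R^3$ showing that the slope threshold cannot be removed, and that the $C^{1,\alpha}$ decay at branch points known for $Q=2$ fails for $Q=8$.
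\end{abstract}

\maketitle

\section*{Introduction}

By Allard's theorem \cite{All72}, a stationary integral $n$-varifold in $\R^{n+k}$ lying close to a plane of multiplicity one is the graph of a function whose derivatives are bounded linearly by its $L^2$ norm. Near a plane of multiplicity $Q\ge2$ the varifold need not be a graph. Even when it is known to be the graph of a Lipschitz $Q$-valued function $u$, it is not clear that $u$ controls $Du$.

For $Q=2$ this question was answered by Becker-Kahn, Minter and Wickramasekera \cite[Theorem B]{BMW25}. They showed that, if $\|u\|_{L^2(B_1)}$ is small, then $\mathrm{Lip}(u|_{B_{1/2}})\le C\|u\|_{L^2(B_1)}$ and $u$ is $C^{1,\alpha}$ in a generalised sense. The core of their proof is a regularity theory for coarse blow-ups, including the classification of those of degree one. In \cite[Remark C]{BMW25} they raise the problem for arbitrary $Q$, and note that Lipschitz $Q$-valued graphs belong to its most general (``no splitting'') case. That problem for graphs is the subject of this paper.

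The new difficulty for $Q\ge3$ is the variety of ways in which sheets can \emph{fold}. When several sheets meet along a hypersurface, stationarity requires, to leading order, only that their normal derivatives have the same sum and the same sum of squares on the two sides. This is the law of an elastic collision. Folds involving different groups of sheets may run into one another, so there is no short list of model cones.

The estimates available for arbitrary $Q$ exclude folds. Luchese \cite{Luc26a,Luc26b} and Stanbury \cite{Sta26} start from $C^{1,\alpha}$, $C^1$ or $W^{2,2}$ regularity, Minter--Xiao \cite{MX26} treat stable immersions with small singular set, and Krummel--Minter--Wickramasekera \cite{KMW26} take $\eps$-regularity as a hypothesis. Without such assumptions, the preprints \cite{OAI26a,OAI26b} bound the size of the singular set of a stationary integral varifold, and Lee \cite{Lee26} proves H\"older continuity, with some exponent, for the linearised problem. These do not provide gradient estimates.

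We call a Lipschitz function $u:\Omega\to\A_Q(\R^k)$, where $\Omega\subset\R^n$ is open, a \emph{stationary graph} if the varifold associated to its graph is stationary in $\Omega\times\R^k$. Writing $u^\alpha$ for its sheets, we put
\[
|Du|^2=\sum_\alpha|Du^\alpha|^2,\qquad \slope(u)=\operatorname*{ess\,sup}_\Omega\,\max_\alpha|Du^\alpha|.
\]
Our main result is the following.

\begin{thmx}\label{thm:A}
For all $n\ge2$ and $k,Q\ge1$ there is $L_0=L_0(n,k,Q)\in(0,1]$ with the following properties.
\begin{enumerate}
\item If $u:B_1\to\A_Q(\R^k)$ is a stationary graph with $\slope(u)\le L_0$, then for every $p<\infty$,
\[
\|Du\|_{L^p(B_{1/2})}\le C(n,k,Q,p)\,\|u\|_{L^2(B_1)}.
\]
\item Let $u_j$ be such graphs, with $0<a_j:=\|u_j\|_{L^2(B_1)}\to0$. Along a subsequence, $u_j/a_j$ converges locally uniformly to a function $v$, and $|Du_j|/a_j\to|Dv|$ in $L^p_\loc(B_1)$ for every $p<\infty$. The coarse blow-up $v$ is locally Lipschitz, $|Dv|^2$ is subharmonic, and
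\[
\|Dv\|_{L^\infty(B_{1/2})}\le C(n)\,\|v\|_{L^2(B_1)}.
\]
\item If such a $v$ is homogeneous of degree one, then it is piecewise linear with finitely many pieces, and the matrix $\sum_\alpha(Dv^\alpha)^TDv^\alpha$ is constant.
\end{enumerate}
\end{thmx}

Part (1) gives a $C^{0,\mu}$ estimate, linear in $\|u\|_{L^2}$, for every $\mu<1$. By scaling it also shows that an entire stationary graph with slope at most $L_0$ and growth $O(|x|^\mu)$, $\mu<1$, is constant. Part (2) excludes, for these graphs, the concentration of tilt-excess which \cite{BMW25} identifies as a key obstacle.

Theorem \ref{thm:A} is deduced from a result on the linearised problem, that is, on \emph{Dir-stationary} functions (see Section \ref{sec:prelim}).

\begin{thmx}\label{thm:B}
There is $\gamma_0=\gamma_0(k,Q)\in[\frac12,1)$ such that the following holds for every $n$. Suppose that $u:B_1\to\A_Q(\R^k)$ is Dir-stationary and locally $\gamma$-H\"older for some $\gamma>\gamma_0$. Then $u$ is locally Lipschitz, $|Du|^2$ is subharmonic, and
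\[
\|Du\|_{L^\infty(B_{1/2})}\le C(n)\,\|u\|_{L^2(B_1)}.
\]
If $u$ is also homogeneous of degree one, it is as described in Theorem \ref{thm:A}(3).
\end{thmx}

The $Q$-valued function $z^{(Q-1)/Q}$ on $\mathbb C$ shows that some threshold $\gamma_0$ is needed. For $C^1$ functions a Bochner inequality was already available (see the introduction of \cite{Luc26b}). Subharmonicity of the energy density is also familiar for harmonic maps into non-positively curved spaces \cite{GS92}. Theorem \ref{thm:B} assumes neither continuity of the gradient nor any minimising property.

The theorem for $Q=2$ in \cite{BMW25} allows any Lipschitz constant and gives power decay at branch points. Both features are lost for general $Q$, already for surfaces in $\R^3$.

\begin{thmx}\label{thm:C}
Let $n=2$, $k=1$ and $L>0$.
\begin{enumerate}
\item There are $Q$, $p<\infty$ and stationary graphs $u_j:B_1\to\A_Q(\R)$ with $\slope(u_j)\le L$ and $\|u_j\|_{L^\infty}\to0$, such that $\|Du_j\|_{L^p(B_{1/2})}/\|u_j\|_{L^\infty}\to\infty$.
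\item There is a stationary graph $u:B_1\to\A_8(\R)$ with $\slope(u)\le L$ whose unique tangent cone at the origin is the horizontal plane with multiplicity $8$, but for which $r^{-4-2\alpha}\int_{B_r}|u|^2\to\infty$ as $r\to0$, for every $\alpha>0$.
\end{enumerate}
\end{thmx}

\begin{remarkx}[What is not proved]
We do not obtain the endpoint $p=\infty$ in Theorem \ref{thm:A}(1). The Lipschitz estimate is established for the blow-ups, not for the graphs themselves. Nor do we prove uniqueness of tangent cones. Both remain open under the hypotheses of Theorem \ref{thm:A}. The constants $L_0$ and $\gamma_0$ are not explicit.
\end{remarkx}

\subsection*{Overview of the Proof}

We never describe the singular set. At a given point, we subtract from each group of coinciding sheets its average, which is harmonic. For a Lipschitz solution the remainder has frequency at least $1$, and frequency monotonicity then says that $|Du|^2$ has the sub-mean value property at that point. Subharmonicity therefore reduces to upper semi-continuity of $|Du|^2$. We derive the latter from the fact that the energy of a homogeneous solution has its barycentre at the origin (Section \ref{sec:reg}).

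Lipschitz bounds do not survive a blow-up, so we must also exclude frequencies slightly below $1$. Subharmonicity does this in dimensions three and higher. In dimension two, homogeneous solutions are closed billiard trajectories on a sphere, and only finitely many lengths in the relevant range can occur (Section \ref{sec:gap}). Theorem \ref{thm:A} then follows by scaling and covering arguments (Section \ref{sec:main}). The examples come from folding up a single-valued solution of a weighted minimal surface equation (Section \ref{sec:ex}).

\section{Notation and Preliminaries}\label{sec:prelim}

For multi-valued functions we refer to \cite{Alm00,DLS11}. For a Sobolev function $f$, single- or multi-valued, write
\[
e_r(f;x)=\frac1{|B_r|}\int_{B_r(x)}|Df|^2 .
\]
For single-valued $f$, put $T(f)=|Df|^2I-2(Df)^TDf$.

\subsection{First variation}
Let $u$ be a stationary graph with $\slope(u)\le1$. Put $g^\alpha=I+(Du^\alpha)^TDu^\alpha$ and $A^\alpha=\sqrt{\det g^\alpha}\,(g^\alpha)^{-1}$. Then $C^{-1}I\le A^\alpha\le CI$, and
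\[
A^\alpha=I+\tfrac12T(u^\alpha)+O(|Du^\alpha|^4).
\]
Let $u^{\kappa,\alpha}$ be the $\kappa$-th coordinate of $u^\alpha$. Vertical and horizontal variations give
\begin{align}
\int\sum_\alpha A^\alpha Du^{\kappa,\alpha}\cdot D[\psi(x,u^\alpha)]&=0\qquad(1\le\kappa\le k),\label{eq:outer}\\
\Big|\int\sum_\alpha T(u^\alpha):DX\Big|&\le C\int|Du|^4|DX|,\label{eq:inner}
\end{align}
for all smooth $\psi(x,y)$ and $X(x)$ with compact support in $x$. Taking $\psi=\zeta^2y^\kappa$ yields
\begin{equation}\label{eq:cacc}
\int\zeta^2|Du|^2\le C\int|D\zeta|^2|u|^2.
\end{equation}
The rescaling $u\mapsto r^{-1}u(x_0+r\,\cdot)$ preserves both stationarity and slope.

A continuous $u\in W^{1,2}_\loc$ is \emph{Dir-stationary} if \eqref{eq:outer} holds with $A^\alpha=I$, and \eqref{eq:inner} holds with right-hand side $0$.

\subsection{Ordered coordinates}
For each $\kappa$, arrange the numbers $u^{\kappa,\alpha}(x)$ in a list $w^\kappa_1(x)\le\dots\le w^\kappa_Q(x)$. Together the $k$ lists form a single-valued map $w$ into $\R^{kQ}$, the \emph{ordered coordinates} of $u$. This device appears in \cite{BMW25} and \cite[Section 2.1]{Lee26}.

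If $u$ is continuous and in $W^{1,2}_\loc$, so is $w$. For a.e.\ $x$ and each $\kappa$, the pairs $(w^\kappa_i,Dw^\kappa_i)$ are a permutation of the pairs $(u^{\kappa,\alpha},Du^{\kappa,\alpha})$. Hence
\[
|w|=|u|,\qquad (Dw)^TDw=\sum_\alpha(Du^\alpha)^TDu^\alpha,\qquad T(w)=\sum_\alpha T(u^\alpha).
\]
Choosing the permutation measurably, we write $A^\kappa_i$ for the matrix $A^\alpha$ that goes with $w^\kappa_i$.

\section{The Limiting Class and its General Properties}\label{sec:class}

Let $\LL$ be a finite family of linear subspaces of $\R^D$ which contains $\R^D$ and is closed under intersection. Write $P_0$ for its smallest member, and $P(y)$ for the smallest member containing $y$. The \emph{rank} of $\LL$ is $D-\dim P_0$. Let $\pi_P$ be the orthogonal projection onto $P$. Each $y$ has a neighbourhood $O_y$ that meets only those members which contain $y$, so that
\begin{equation}\label{eq:semi}
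P(y')\supset P(y)\qquad\text{for }y'\in O_y.
\end{equation}

\begin{defn}
Let $\Omega\subset\R^n$ be open, $n\ge1$. A continuous map $w\in W^{1,2}_\loc(\Omega;\R^D)$ is \emph{$\LL$-harmonic} if each $x_0\in\Omega$ has a neighbourhood on which $\pi_{P(w(x_0))}w$ is harmonic. It is \emph{$\LL$-stationary} if, in addition, $\dv T(w)=0$ in the sense of distributions.
\end{defn}

The relevant family is $\LL_{k,Q}$, which consists of the subspaces of $\R^{kQ}$ defined by any set of equations of the form $y^\kappa_i=y^\kappa_{i+1}$. Here $\pi_{P(y)}$ averages over each maximal run of equal consecutive entries in the lists of $y$.

\begin{lemma}\label{lem:dir}
The ordered coordinates of a Dir-stationary function are $\LL_{k,Q}$-stationary.
\end{lemma}

\begin{proof}
Near $x_0$, the entries that belong to one run of the list $w^\kappa(x_0)$ stay away from the other entries of that list. Testing \eqref{eq:outer} with $\psi=\zeta(x)\chi(y^\kappa)$, for a suitable cut-off $\chi$, shows that their sum is harmonic there.
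\end{proof}

We shall argue repeatedly by induction on the rank, using two observations. Let $w$ be $\LL$-harmonic, or $\LL$-stationary.
\begin{enumerate}
\item[(R1)] The map $h=\pi_{P_0}w$ is harmonic in $\Omega$, and $v=w-h$ is again $\LL$-harmonic, or $\LL$-stationary. Indeed $P(v(x))=P(w(x))$, the quantities $|w|^2$, $|Dw|^2$ and $T(w)$ are the sums of those for $h$ and $v$, and $\dv T(h)=0$.
\item[(R2)] Near $x_0$, the map $w$ has the same property for the subfamily $\{P\in\LL:P\supset P(w(x_0))\}$, by \eqref{eq:semi}. If $v(x_0)\neq0$, this subfamily has smaller rank.
\end{enumerate}
In rank zero, $w$ is harmonic.

\begin{lemma}\label{lem:energy}
If $w$ is $\LL$-harmonic, then $\Delta|w|^2=2|Dw|^2$ in the sense of distributions.
\end{lemma}

\begin{proof}
We induct on the rank. By (R1) it is enough to consider $v$. By (R2) and the inductive hypothesis,
\[
\int\zeta|Dv|^2+\tfrac12D|v|^2\cdot D\zeta=0
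\]
for smooth $\zeta$ with compact support in $\{v\ne0\}$, and hence for bounded $W^{1,2}$ functions with such support. Given $\varphi\in C^\infty_c(\Omega)$, take $\zeta=\varphi\min\{1,(|v|/\eps-1)_+\}$. The term in which the second factor is differentiated is at most $C\int_{\operatorname{spt}\varphi\cap\{\eps<|v|<2\eps\}}|Dv|^2$, which tends to $0$ with $\eps$. Since $Dv=0$ a.e.\ on $\{v=0\}$, the identity holds with $\zeta=\varphi$.
\end{proof}

\begin{lemma}\label{lem:compact}
If $\LL$-stationary maps $w_j$ converge locally uniformly to $w$, then they converge strongly in $W^{1,2}_\loc$, and $w$ is $\LL$-stationary.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:energy} the energies are locally bounded. Put $P=P(w(x_0))$. By \eqref{eq:semi}, $\pi_Pw_j$ is harmonic on a fixed neighbourhood of $x_0$ for all large $j$. So $w$ is $\LL$-harmonic. Lemma \ref{lem:energy}, applied to $w_j$ and to $w$, gives $\int\varphi|Dw_j|^2\to\int\varphi|Dw|^2$ for all $\varphi\in C^\infty_c$. Thus the convergence is strong, and $\dv T(w)=0$.
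\end{proof}

We recall Almgren's frequency function. Let $v$ be $\LL$-stationary on $B_R(z)$, and set
\[
H(r)=r^{1-n}\int_{\del B_r(z)}|v|^2,\qquad E(r)=r^{2-n}\int_{B_r(z)}|Dv|^2,\qquad N=E/H .
\]
Lemma \ref{lem:energy} and the equation $\dv T(v)=0$ are the only inputs to the usual computation \cite[Chapter 3]{DLS11}, which gives
\[
H'=\frac{2E}r,\qquad E'=2r^{2-n}\int_{\del B_r(z)}|\del_rv|^2\ge\frac{2NE}r .
\]
Either $v\equiv0$ on $B_R(z)$, and we put $N(0+)=\infty$, or $H>0$ and $N$ is non-decreasing. In the latter case $N\equiv\beta$ exactly when $v$ is homogeneous of degree $\beta$ about $z$. The formula for $E'$ shows that
\begin{equation}\label{eq:mono}
N(0+)\ge\gamma\quad\Longrightarrow\quad r^{2-2\gamma}e_r(v;z)\ \text{is non-decreasing on }(0,R).
\end{equation}
The formula for $H'$ shows that $N(0+)\ge\gamma$ whenever $|v(x)|\le C|x-z|^\gamma$ near $z$.

\begin{defn}
If $w$ is $\LL$-stationary, its \emph{order} $\ord_w(z)$ is the value of $N(0+)$ at $z$ for the map $w-\pi_{P(w(z))}w$. By (R2) and (R1), this map is stationary near $z$.
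\end{defn}

The order is unchanged by the reductions (R1) and (R2). At a zero of the map $v$ in (R1), it is the frequency of $v$ itself. If $w$ is locally $\gamma$-H\"older, then $\ord_w\ge\gamma$ everywhere.

\section{Regularity of Maps of Order at Least One}\label{sec:reg}

\begin{lemma}\label{lem:balance}
Let $v$ be $\LL$-stationary on $\R^n$, Lipschitz, and homogeneous of degree one. Then $\int_{\del B_1}(x\cdot\xi)|Dv|^2=0$ for all $\xi\in\R^n$.
\end{lemma}

\begin{proof}
Put $f=|v|^2$, which is $C^1$ by Lemma \ref{lem:energy}, and
\[
a=\int_{\del B_1}(x\cdot\xi)|Dv|^2,\qquad b=\int_{\del B_1}(x\cdot\xi)f .
\]
The flux of $T(v)\xi$ through $\del B_1$ vanishes, and $\del_rv=v$ there. Hence, by homogeneity,
\[
a=\int_{\del B_1}\del_\xi f=(n+1)\int_{B_1}\del_\xi f=(n+1)b.
\]
On the other hand, Green's formula and Lemma \ref{lem:energy} give
\[
b=\int_{B_1}(x\cdot\xi)\Delta f=\frac{2a}{n+1}.
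\]
So $a=b=0$.
\end{proof}

\begin{theorem}\label{thm:sub}
Let $w$ be $\LL$-stationary on $\Omega$, with $\ord_w\ge1$ everywhere. Then $w$ is locally Lipschitz and $|Dw|^2$ is subharmonic.
\end{theorem}

\begin{proof}
We induct on the rank. By (R1) we may replace $w$ by $v$. Write $Z=\{v=0\}$ and $e_r(x)=e_r(v;x)$. By (R2) and the inductive hypothesis, $|Dv|^2$ is subharmonic on $\Omega\setminus Z$. Thus $e_r(x)$ is non-decreasing in $r$ as long as $B_r(x)\subset\Omega\setminus Z$. If $z\in Z$, then \eqref{eq:mono} shows that $e_r(z)$ is non-decreasing as long as $B_r(z)\subset\Omega$.

Consequently $e^*(x)=\lim_{r\to0}e_r(x)$ exists at every point. It equals $|Dv|^2$ a.e., and it satisfies $e^*(x)\le e_r(x)$ for all small $r$. It is therefore enough to prove that $e^*$ is upper semi-continuous. This is known off $Z$, so fix $x_0\in Z$.

\textbf{Step 1:} \emph{A Lipschitz bound.} Fix a small $R>0$. Let $y\notin Z$ be close to $x_0$, let $z$ be a nearest point of $Z$, and put $d=|y-z|$. Then
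\[
e^*(y)\le e_d(y)\le2^ne_{2d}(z)\le2^ne_R(z).
\]
Also $e^*\le e_R$ on $Z$. So $v$ is Lipschitz near $x_0$, and $M=\limsup_{y\to x_0}e^*(y)$ is finite. We may assume that $M>0$. Choose $y_j\to x_0$ with $e^*(y_j)\to M$. If infinitely many $y_j$ lie in $Z$, then $e_R(x_0)=\lim e_R(y_j)\ge M$ for all small $R$, and we are done.

\textbf{Step 2:} \emph{Two blow-ups.} Otherwise, let $z_j\in Z$ be nearest to $y_j$, and put $d_j=|y_j-z_j|>0$. Pass to a subsequence such that $(y_j-z_j)/d_j\to\xi$, and such that $d_j^{-1}v(z_j+d_j\,\cdot)$ converges locally uniformly to a Lipschitz map $\tilde v$ on $\R^n$.

By Lemma \ref{lem:compact}, $\tilde v$ is $\LL$-stationary and $|D\tilde v|^2\le M$ a.e. Moreover $e_1(\tilde v;\xi)=\lim e_{d_j}(y_j)\ge M$. Hence $|D\tilde v|^2=M$ a.e.\ on $B_1(\xi)$, a ball which has the origin on its boundary.

Since $\tilde v$ is Lipschitz and $\tilde v(0)=0$, the function $e_r(\tilde v;0)$ is non-decreasing by \eqref{eq:mono}. Let $\mu$ be its limit as $r\to0$, and let $\hat v$ be a limit of $\rho^{-1}\tilde v(\rho\,\cdot)$ along some sequence $\rho\to0$. Then $\hat v$ is Lipschitz and $\LL$-stationary, $\hat v(0)=0$, and $e_r(\hat v;0)=\mu$ for all $r$. Furthermore,
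\[
|D\hat v|^2\le M\ \text{ a.e.},\qquad |D\hat v|^2=M\ \text{ a.e.\ on }\{x\cdot\xi>0\}.
\]
In particular $\mu>0$. For $\hat v$ we have $E(r)=cr^2$, so $E'\ge2NE/r$ gives $N\le1$. The Lipschitz bound gives $N\ge1$. Thus $\hat v$ is homogeneous of degree one.

\textbf{Step 3:} \emph{Conclusion.} Lemma \ref{lem:balance} gives
\[
\int_{\del B_1}(x\cdot\xi)\big(M-|D\hat v|^2\big)=0 .
\]
The integrand is non-positive. So $|D\hat v|^2=M$ a.e., and $\mu=M$. By monotonicity at the points $z_j\in Z$, for every small $R$,
\[
e_R(x_0)=\lim e_R(z_j)\ge\lim e_{d_j}(z_j)=e_1(\tilde v;0)\ge M.
\]
Letting $R\to0$ gives $e^*(x_0)\ge M$.
\end{proof}

We call a continuous map \emph{piecewise affine} if, near each point, it takes its values among those of finitely many affine maps. It is then affine on each cell of a polyhedral subdivision of a neighbourhood of that point.

\begin{theorem}\label{thm:PL}
Let $w$ be $\LL$-stationary on a ball, with $|Dw|^2$ constant. Then $w$ is piecewise affine, and $2(Dw)^TDw=D^2|w|^2$ is a constant matrix. This applies in particular if $w$ is locally Lipschitz and homogeneous of degree one.
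\end{theorem}

\begin{proof}
We induct on the rank, and use the notation of (R1). The functions $|Dh|^2$ and $|Dv|^2$ are subharmonic and have constant sum, so both are harmonic. Since $\Delta|Dh|^2=2|D^2h|^2$, the map $h$ is affine and $|Dv|^2$ is constant. So we need only consider $v$, and we may assume $v\not\equiv0$.

By Lemma \ref{lem:energy}, $|v|^2$ is real-analytic. By (R2) and the inductive hypothesis, the conclusions hold locally on $\{v\ne0\}$. It follows that $|v|^2$ is a polynomial of degree at most two. Its zero set is null, so $(Dv)^TDv$ equals the constant matrix $G=\frac12D^2|v|^2$ a.e.

It remains to examine $v$ near a zero, which we take to be the origin. There $|v|^2=x\cdot Gx$. Hence $\del_\xi v=0$ for $\xi\in\ker G$, and
\[
|x\cdot Dv-v|^2=x\cdot Gx-x\cdot D|v|^2+|v|^2=0.
\]
So $v$ is invariant along $\ker G$ and homogeneous of degree one. It has no zeros on a small sphere in $(\ker G)^\perp$, and finitely many affine maps describe it near that compact set. Those which agree with $v$ on an open set are linear and invariant along $\ker G$, so they describe $v$ near the origin.

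Finally, let $w$ be locally Lipschitz and homogeneous of degree one. Then $|Dw|^2$ is subharmonic by Theorem \ref{thm:sub}, and it is invariant under dilations. So it attains its maximum at the origin, and is constant.
\end{proof}

\section{A Frequency Gap Below One}\label{sec:gap}

In one variable, stationarity means that the speed is constant, and $\LL$-stationary maps are billiard trajectories. The next lemma is of the type proved by Sinai \cite{Sin78} and by Burago--Ferleger--Kononenko \cite{BFK98}. We include a proof because our trajectories may run inside the subspaces.

\begin{lemma}\label{lem:corners}
An $\LL$-stationary map $\xi$ on an interval is piecewise affine, with a number of corners bounded in terms of $\LL$ only.
\end{lemma}

\begin{proof}
We induct on the rank. By (R1) we may assume that $\xi$ takes values in $P_0^\perp$ and has unit speed. Lemma \ref{lem:energy} gives $|\xi|^2=a+(t-t_0)^2$, and $a\ge0$ because $|\xi|$ is $1$-Lipschitz. Hence the direction $\xi/|\xi|$ has speed $\sqrt a/(a+(t-t_0)^2)$.

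If $a=0$, the only possible corner is at $t_0$. If $a>0$, the curve $\xi/|\xi|$ has length at most $\pi$. Let $\ell$ be a Lebesgue number for the cover of the unit sphere of $P_0^\perp$ by the sets $O_y$, with $y$ in that sphere. The interval splits into at most $\pi/\ell+1$ pieces, on each of which $\xi/|\xi|$ stays in a single $O_y$. On such a piece, $\xi$ is stationary for the family $\{P\in\LL:P\supset P(y)\}$. This has smaller rank, so the inductive hypothesis applies.
\end{proof}

\begin{lemma}\label{lem:plane}
Only finitely many $\beta\in(\frac12,1)$ occur as degrees of non-zero homogeneous $\LL$-stationary maps on $\R^2$.
\end{lemma}

\begin{proof}
Let $v=r^\beta\phi(\theta)$ be such a map. Since $\dv T(v)=0$, the function $\del_zv\cdot\del_zv$ is entire. It is homogeneous of degree $2\beta-2<0$, so it vanishes. Thus $\phi\cdot\phi'=0$ and $|\phi'|=\beta|\phi|$, and we may normalise so that $|\phi|=1$.

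Then $c(s)=\phi(s/\beta)$ is a closed unit-speed curve of length $2\pi\beta$ on the unit sphere. Near each $s_0$, the function $\pi_{P(c(s_0))}c$ solves $y''+y=0$. It follows that, for any $s_1$, the map
\[
\xi(t)=\sqrt{1+t^2}\;c(s_1+\arctan t)
\]
has unit speed and is $\LL$-stationary.

By Lemma \ref{lem:corners}, $c$ is a closed geodesic polygon with a number of vertices $p_1,\dots,p_J$ bounded in terms of $\LL$. Adding vertices if necessary, we may assume that all sides have length in $(0,\pi)$. Let $P_i=P(p_i)$. The function $\pi_{P_i}c'$ is continuous as $c$ passes through $p_i$. This says that $(p_1,\dots,p_J)$ is a critical point of the perimeter $\sum_i\arccos(p_i\cdot p_{i+1})$ on the manifold
\[
\{(p_1,\dots,p_J):p_i\in P_i,\ |p_i|=1,\ p_i\ne\pm p_{i+1}\}.
\]
The critical set is semialgebraic, so it is a finite union of connected smooth manifolds \cite[Chapter 2]{BCR98}. The perimeter is constant on each of them. As there are only finitely many sequences $(P_1,\dots,P_J)$, there are only finitely many possible lengths $2\pi\beta$.
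\end{proof}

Let $\gamma_0(\LL)<1$ be the maximum of $\frac12$ and the degrees in Lemma \ref{lem:plane}. A map that is stationary for a subfamily $\LL'\subset\LL$ is also $\LL$-stationary, so $\gamma_0(\LL')\le\gamma_0(\LL)$.

\begin{theorem}\label{thm:gap}
Let $w$ be $\LL$-stationary, with $\ord_w\ge\gamma$ everywhere for some $\gamma>\gamma_0(\LL)$. Then $\ord_w\ge1$ everywhere.
\end{theorem}

\begin{proof}
We may assume $\gamma<1$, and we induct on the rank. Let $\FF$ be the class of $\LL$-stationary maps, on open subsets of $\R^n$, that take values in $P_0^\perp$ and have order at least $\gamma$ everywhere. By (R1) it suffices to treat $v\in\FF$. By (R2), the inductive hypothesis and Theorem \ref{thm:sub}, each $v\in\FF$ is locally Lipschitz, with $|Dv|^2$ subharmonic, away from its zero set $Z$.

\textbf{Step 1:} \emph{Compactness of $\FF$.} Suppose that $v\in\FF$ is defined on $B_3(y)$. Let $r\le1$ and $d=\dist(y,Z)$. If $d\ge1$, then $e_r(v;y)\le e_1(v;y)$. If $d<1$, let $z\in Z$ be nearest to $y$ and put $\rho=\max\{r,d\}$. Subharmonicity and \eqref{eq:mono} give
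\[
e_r(v;y)\le e_\rho(v;y)\le2^ne_{2\rho}(v;z)\le2^n\rho^{2\gamma-2}e_2(v;z).
\]
In both cases $e_r(v;y)\le Cr^{2\gamma-2}\int_{B_3(y)}|Dv|^2$.

Now let $v_j\in\FF$ be defined on balls exhausting $\R^n$, with $v_j(0)=0$ and locally bounded energies. By Morrey's lemma and Lemma \ref{lem:compact}, a subsequence converges, locally uniformly and strongly in $W^{1,2}_\loc$, to an $\LL$-stationary map $v$. We claim that $v\in\FF$.

Fix $y$. If, along a subsequence, there are zeros $z_j\to y$ of $v_j$, then $v(y)=0$ and the inequalities $E\ge\gamma H$ about $z_j$ pass to the limit. So $\ord_v(y)\ge\gamma$. Otherwise some ball about $y$ contains no zero of $v_j$ for large $j$. Then $|Dv_j|^2$ is subharmonic there, so $v$ is Lipschitz near $y$ and $\ord_v(y)\ge1$.

\textbf{Step 2:} \emph{Dimension reduction.} Suppose that some $v\in\FF$ has a point $z$ of order $\beta<1$. Then $z$ is a zero of $v$. By frequency monotonicity and Step 1, the maps $H(\rho)^{-1/2}v(z+\rho\,\cdot)$ converge, along some sequence $\rho\to0$, to a non-zero member of $\FF$ which is homogeneous of degree $\beta$.

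Among the non-zero homogeneous members of $\FF$ on $\R^n$ with degree in $[\gamma,1)$, choose one that is invariant under translation along a subspace $S$ of the largest possible dimension. Call it $v$, and call its degree $\beta$. If $v$ had order less than $1$ at some $y\notin S$, the same blow-up at $y$ would be invariant along $S+\R y$, contrary to the choice of $S$. So Theorem \ref{thm:sub} shows that $|Dv|^2$ is subharmonic off $S$.

Regard $v$ as an $\LL$-stationary map on $S^\perp=\R^d$, where $d\ge1$. If $d=1$, then $|v'|$ is constant, which forces $\beta=1$. If $d=2$, we contradict the definition of $\gamma_0(\LL)$. If $d\ge3$, the spherical means of $|Dv|^2$ are $cr^s$, with $c>0$ and $s=2\beta-2\in(-1,0)$. But $\Delta r^s=s(s+d-2)r^{s-2}<0$, contradicting subharmonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $\gamma_0=\gamma_0(\LL_{k,Q})$. The ordered coordinates $w$ of $u$ are $\LL_{k,Q}$-stationary by Lemma \ref{lem:dir}, and have order at least $\gamma$. By Theorems \ref{thm:gap} and \ref{thm:sub}, $|Du|^2=|Dw|^2$ is locally bounded and subharmonic. The estimate follows from the sub-mean value inequality and Lemma \ref{lem:energy}.

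If $u$ is homogeneous of degree one, then $w$ is piecewise linear by Theorem \ref{thm:PL}. On each piece, $u$ takes its values among those of the finitely many linear $Q$-valued functions obtained by matching up the entries of the $k$ lists. Two distinct such functions agree only on a finite union of proper subspaces. By continuity, $u$ is linear on each cell of a finer subdivision.
\end{proof}

\section{Coarse Blow-Ups and Proof of the Main Theorem}\label{sec:main}

From now on $\LL=\LL_{k,Q}$ and $\gamma=(1+\gamma_0)/2$. The constants $c_j$ in the next lemma allow groups of sheets to move infinitely far apart.

\begin{lemma}\label{lem:blowup}
Let $\Omega$ be $\R^n$ or a ball centred at $0$. Let $u_j$ be stationary graphs with $\slope(u_j)\le1$, defined on domains exhausting $\Omega$, with ordered coordinates $w_j$. Let $a_j\downarrow0$, and suppose that the maps $w_j/a_j$ are locally equicontinuous and have locally bounded energies.

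Then there are $c_j\in\R^{kQ}$ such that a subsequence of $f_j=w_j/a_j-c_j$ converges, locally uniformly and strongly in $W^{1,2}_\loc$, to an $\LL$-stationary map $f$. If $w_j(0)/a_j$ is bounded, one may take $c_j=0$.
\end{lemma}

\begin{proof}
Pass to a subsequence such that each gap between consecutive entries in the lists of $w_j(0)/a_j$ either stays bounded or tends to infinity. The unbounded gaps cut each list into \emph{groups}. On each group, let $c_j$ be constant and equal to the first entry of $w_j(0)/a_j$ in that group (or take $c_j=0$ if $w_j(0)/a_j$ is bounded). Then $f_j\to f$ locally uniformly and weakly in $W^{1,2}_\loc$, along a further subsequence. Since $Du_j\to0$ in $L^2_\loc$, the matrices $A^\kappa_{j,i}$ converge to $I$ boundedly and locally in measure.

Fix $x_0$. A \emph{block} is a maximal set $\mathcal I$ of indices, in one group of one list $\kappa$, on which $f(x_0)$ is constant. On a small ball about $x_0$, and for large $j$, the entries of $w_j$ in a block lie in an interval at positive distance from the other entries of that list. So \eqref{eq:outer}, with a cut-off in $y^\kappa$, gives
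\[
\int\sum_{i\in\mathcal I}A^\kappa_{j,i}Df^\kappa_{j,i}\cdot D\zeta=0,\qquad
\int\sum_{i\in\mathcal I}A^\kappa_{j,i}Df^\kappa_{j,i}\cdot D(\zeta f^\kappa_{j,i})=0,
\]
for smooth $\zeta$ supported in this ball.

By the first identity, the sum of the entries of $f$ over a block is harmonic near $x_0$. Each maximal run of equal consecutive entries of $f(x_0)$ is a union of blocks. Hence $f$ is $\LL$-harmonic, and Lemma \ref{lem:energy} applies to it. Summing the second identity over all blocks, we obtain
\[
\int\zeta\sum_{\kappa,i}A^\kappa_{j,i}Df^\kappa_{j,i}\cdot Df^\kappa_{j,i}\ \longrightarrow\ -\frac12\int D|f|^2\cdot D\zeta=\int\zeta|Df|^2 .
\]
It follows that $\int\zeta\sum A^\kappa_{j,i}D(f^\kappa_{j,i}-f^\kappa_i)\cdot D(f^\kappa_{j,i}-f^\kappa_i)\to0$. So the convergence is strong.

In particular, $|Du_j|^2/a_j^2$ is locally equi-integrable. Since $|Du_j|^2\to0$ boundedly and locally in measure, we get $|Du_j|^4/a_j^2\to0$ in $L^1_\loc$. Dividing \eqref{eq:inner} by $a_j^2$ now gives $\dv T(f)=0$.
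\end{proof}

We determine $L_0$ by a scaling argument in the manner of Simon \cite{Sim97}.

\begin{prop}\label{prop:morrey}
There are $L_0\in(0,1]$ and $C$, depending on $n,k,Q$, such that every stationary graph $u$ on $B_1$ with $\slope(u)\le L_0$ satisfies
\[
K(u):=\sup\ d(x)^{n-2+2\gamma}\,r^{2-2\gamma}e_r(u;x)\le C\int_{B_1}|Du|^2 .
\]
Here $d(x)=1-|x|$, and the supremum is over $x\in B_1$ and $0<r\le d(x)/2$.
\end{prop}

\begin{proof}
The supremum is finite, since $u$ is Lipschitz. If the proposition fails, there are $u_j$ with $\slope(u_j)\to0$ and $K(u_j)>j\int_{B_1}|Du_j|^2$. Choose $(x_j,r_j)$ attaining at least $K(u_j)/2$. The quantity in the supremum is at most $C(d(x)/r)^{n-2+2\gamma}\int_{B_1}|Du_j|^2$, so $d(x_j)/r_j\to\infty$.

Put $\tilde u_j=r_j^{-1}u_j(x_j+r_j\,\cdot)$ and $a_j^2=e_{r_j}(u_j;x_j)$. Then $a_j\to0$. For each $R$ and all large $j$, the definition of $K(u_j)$ gives
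\[
e_r(\tilde u_j;x)\le3a_j^2r^{2\gamma-2}\qquad\text{for }|x|\le R,\ r\le R.
\]
By Morrey's lemma, Lemma \ref{lem:blowup} applies. It yields an $\LL$-stationary map $f$ on $\R^n$ with $e_1(f;0)=1$, and with $e_r(f;x)\le3r^{2\gamma-2}$ for all $x$ and $r$. This map is $\gamma$-H\"older. By Theorems \ref{thm:gap} and \ref{thm:sub}, $|Df|^2$ is subharmonic. Hence $1\le e_r(f;0)\le3r^{2\gamma-2}$ for all $r\ge1$, which is absurd.
\end{proof}

\begin{prop}\label{prop:approx}
For each $\eta>0$ there is $\eps=\eps(n,k,Q,\eta)\in(0,1)$ such that the following holds. If $u$ is a stationary graph on $B_{2\rho}(x)$ with $\slope(u)\le L_0$ and $e_{2\rho}(u;x)\le\lambda\le\eps$, then
\[
\int_{B_\rho(x)}\big(|Du|^2-2^n\lambda\big)_+\le\eta\lambda\rho^n .
\]
\end{prop}

\begin{proof}
Rescale so that $B_\rho(x)=B_1$, and suppose that there are counterexamples $u_j$ with $\lambda_j=a_j^2\to0$. By Proposition \ref{prop:morrey}, the maps $w_j/a_j$ have locally bounded $\gamma$-H\"older seminorms in $B_2$. The limit $f$ given by Lemma \ref{lem:blowup} is therefore locally $\gamma$-H\"older, and $|Df|^2$ is subharmonic. As $e_2(f;0)\le1$, we have $|Df|^2\le2^n$ a.e.\ on $B_1$. But $|Du_j|^2/\lambda_j\to|Df|^2$ in $L^1(B_1)$, a contradiction.
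\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For (1) we use the covering method of Caffarelli--Peral \cite{CP98}, in the form given by Acerbi--Mingione \cite{AM07}. Put $e=|Du|^2\le Q$. By \eqref{eq:cacc} and a covering argument, it suffices to prove that, for each $q>1$,
\begin{equation}\label{eq:RH}
\int_{B_{1/2}}e^q\le C\Big(\int_{B_1}e\Big)^q .
\end{equation}
Let $\eta>0$, to be chosen, and let $\eps$ be as in Proposition \ref{prop:approx}. For $\frac12\le s<t\le1$, put
\[
F_s(\lambda)=\int_{B_s\cap\{e>\lambda\}}e,\qquad \lambda_0=\Big(\frac{10}{t-s}\Big)^ne_1(u;0).
\]

Suppose that $\lambda_0<\lambda\le\eps$. For a.e.\ $x\in B_s$ with $e(x)>\lambda$, there is $\rho<(t-s)/10$ such that $e_\rho(u;x)=\lambda$ and $e_{10\rho}(u;x)\le\lambda$. By Vitali's lemma we can choose disjoint balls $B^i\subset B_t$ among these balls $B_\rho(x)$, whose fivefold enlargements $5B^i$ cover almost all of $B_s\cap\{e>\lambda\}$. Since $e$ has mean $\lambda$ on $B^i$, we have $\lambda|B^i|\le2\int_{B^i\cap\{e>\lambda/2\}}e$. Proposition \ref{prop:approx} therefore gives
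\[
F_s(2^{n+1}\lambda)\le2\sum_i\int_{5B^i}(e-2^n\lambda)_+\le C(n)\,\eta\,F_t(\lambda/2).
\]

Put $I(s)=\int_0^\eps\lambda^{q-2}F_s(\lambda)\,d\lambda$. Multiply the last inequality by $\lambda^{q-2}$ and integrate, using the trivial bound on $F_s$ for $\lambda\le\lambda_0$. This gives
\[
I(s)\le C(n,q)\,\eta\,I(t)+\frac{C(n,q)}{(t-s)^{n(q-1)}}\Big(\int_{B_1}e\Big)^q .
\]
Fix $\eta$ so that the first coefficient is $\frac12$. The standard iteration lemma \cite[Lemma 6.1]{Giu03} gives $I(\frac12)\le C(\int_{B_1}e)^q$. Finally, because $e\le Q$,
\[
(q-1)\,I(\tfrac12)=\int_{B_{1/2}}e\,\min\{e,\eps\}^{q-1}\ge(\eps/Q)^{q-1}\int_{B_{1/2}}e^q .
\]
This proves \eqref{eq:RH}, and hence (1).

For (2), part (1) bounds $u_j/a_j$ in $W^{1,p}_\loc(B_1)$ for all $p$, and hence in $C^{0,\gamma}_\loc(B_1)$. A subsequence converges locally uniformly to some $v$. By Lemma \ref{lem:blowup} with $c_j=0$, the ordered coordinates converge strongly in $W^{1,2}_\loc$ to those of $v$, and the latter are $\LL$-stationary. Interpolation gives convergence in every $W^{1,p}_\loc$. The remaining assertions of (2) and (3) follow from Theorems \ref{thm:gap}, \ref{thm:sub} and \ref{thm:PL}, exactly as in the proof of Theorem \ref{thm:B}.
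\end{proof}

\section{Examples}\label{sec:ex}

We now prove Theorem \ref{thm:C}. The linear mechanism is the classical singularity of a transmission problem at a corner (cf.\ Kellogg \cite{Kel75}).

Use polar coordinates on $\R^2$, and put $\omega=\pi/3$ and
\[
S_1=\{0<\theta<\omega\},\qquad S_2=\{\omega<\theta<2\omega\},\qquad S=\{0<\theta<2\omega\}.
\]
Let $m_1,m_2$ be positive integers with $2\le m_1/m_2\le3$, and let $m=m_i$ on $S_i$. Suppose that $f$ is Lipschitz on $\overline S\cap B_{1/2}$, vanishes on $\{\theta=0\}$, and satisfies
\begin{equation}\label{eq:weighted}
\int_Sm\,\frac{Df\cdot D\zeta}{\sqrt{1+|Df|^2}}=0
\end{equation}
for all Lipschitz $\zeta$ that are supported in $B_{1/2}$ and vanish on $\{\theta=0\}$.

\subsection{Folding}
Let $G$ be the group of order $6$ generated by the reflections in the lines $\{\theta=0\}$ and $\{\theta=\omega\}$, and let $R$ be the second of these reflections. Let $\tau:\R^2\to\overline{S_1}$ send each point to the point of its $G$-orbit that lies in $\overline{S_1}$. Let $u$ be the function whose values are
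\[
\pm f\circ\tau,\ \text{each with multiplicity }m_1,\qquad \pm f\circ R\circ\tau,\ \text{each with multiplicity }m_2 .
\]
It is Lipschitz and $Q$-valued on $B_{1/2}$, with $Q=2(m_1+m_2)$ and $\slope(u)=\|Df\|_{L^\infty}$.

\begin{lemma}\label{lem:fold}
The function $u$ is a stationary graph.
\end{lemma}

\begin{proof}
Let $W$ be the graph of $f$ with multiplicity $m$. The graph of $u$ is the sum of the images of $W$ under the group $G\times\{\pm1\}$, acting on $\R^2\times\R$. By averaging, it suffices to show that $\delta W(X)=0$ for equivariant vector fields $X$ with compact support in $B_{1/2}\times\R$.

The flow of such a field preserves the vertical planes over the three mirror lines, and also the line $\{\theta=0\}\times\{0\}$. For small times, it therefore carries $W$ to the graph, with multiplicity $m$, of a Lipschitz function that vanishes on $\{\theta=0\}$ and equals $f$ near $\del B_{1/2}$. By \eqref{eq:weighted} and convexity, $f$ minimises $\int m\sqrt{1+|Df|^2}$ among such functions. Hence $\delta W(X)=0$.
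\end{proof}

\subsection{Solutions of small slope}
Fix a smooth radial function $F$ on $\R^2$, with $C^{-1}I\le D^2F\le CI$, such that $F(p)=\sqrt{1+|p|^2}$ for $|p|\le1$. For $0<\sigma<\frac32$ define
\[
\phi_\sigma(\theta)=\begin{cases}\sin\sigma\theta&\text{for }0\le\theta\le\omega,\\ \tan(\sigma\omega)\cos\big(\sigma(2\omega-\theta)\big)&\text{for }\omega\le\theta\le2\omega.\end{cases}
\]
The function $\varphi_a=a\,r\phi_1$ is linear on $S_1$ and on $S_2$, with slopes $a$ and $\sqrt3a$. If $\sqrt3a\le1$, then for test functions $\zeta$ vanishing on $\{\theta=0\}$,
\begin{equation}\label{eq:flux}
\int_Sm\,DF(D\varphi_a)\cdot D\zeta=\frac a2\Big(\frac{m_1}{\sqrt{1+a^2}}-\frac{3m_2}{\sqrt{1+3a^2}}\Big)\int_{\{\theta=\omega\}}\zeta .
\end{equation}
So $\varphi_a$ is a supersolution provided that
\begin{equation}\label{eq:super}
\frac{m_1}{m_2}\ge3\sqrt{\frac{1+a^2}{1+3a^2}} .
\end{equation}
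Assume \eqref{eq:super}. Let $f$ minimise $\int_{S\cap B_1}mF(Df)$, with $f=0$ on $\{\theta=0\}$ and with Lipschitz data between $0$ and $\varphi_a$ on the arc. The comparison principle gives $0\le f\le\varphi_a$.

\begin{lemma}\label{lem:grad}
There is an absolute constant $C_1$ such that $|Df|\le C_1a$ on $S\cap B_{1/2}$. Moreover, $Df$ satisfies scale-invariant H\"older estimates on each $\overline{S_i}\cap B_{1/2}\setminus\{0\}$.
\end{lemma}

\begin{proof}
This is the standard argument for laminates (cf.\ \cite{CKV86}). Extend $f$ by odd reflection across $\{\theta=0\}$ and by even reflection across $\{\theta=2\omega\}$. Given $x\in S\cap B_{1/2}$, rescale $B_{|x|/4}(x)$ to the unit disk. There $|f|\le Ca$ and $\dv(mDF(Df))=0$, where $m$ is constant on each side of some line. Choose coordinates $(s,t)$ with $s$ along this line, and normalise $m$ to lie in $[1,3]$.

By difference quotients, $\del_sf$ lies in $W^{1,2}_\loc$ and solves a uniformly elliptic equation in divergence form. The De Giorgi and Caccioppoli estimates show that $\del_sf$ is locally H\"older with norm at most $Ca$, and that $\int_{B_\rho}|D\del_sf|^2\le Ca^2\rho^{2\alpha}$ on interior disks, for some $\alpha>0$.

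The flux $\Phi=m\,\del_{p_t}F(Df)$ satisfies $\del_t\Phi=-\del_s\big(m\,\del_{p_s}F(Df)\big)$. Hence $|D\Phi|\le C|D\del_sf|$, and by Morrey's lemma $\Phi$ is also locally H\"older with norm at most $Ca$. Finally, $\del_tf$ is a Lipschitz function of $(\del_sf,\Phi/m)$ that vanishes when $\Phi=0$.
\end{proof}

Fix $a>0$ with $\sqrt3a\le1$ and $C_1a\le\min\{1,L\}$. Then $f$ satisfies \eqref{eq:weighted}. After a dilation by a factor $2$, Lemma \ref{lem:fold} produces a stationary graph on $B_1$ with slope at most $L$.

\begin{proof}[Proof of Theorem \ref{thm:C}(1)]
Choose $m_1/m_2\in[2,3)$ satisfying \eqref{eq:super}, and define $\beta<1$ by $\tan^2(\beta\omega)=m_1/m_2$. Then $h=r^\beta\phi_\beta$ lies in $W^{1,2}(S\cap B_1)$ and solves $\dv(mDh)=0$, with zero Dirichlet data on $\{\theta=0\}$ and zero Neumann data on $\{\theta=2\omega\}$.

For small $\eps>0$ we have $\eps\phi_\beta\le a\phi_1$. Let $f_\eps$ be the minimiser with data $\eps h$ on the arc. Comparison with a constant gives $0\le f_\eps\le C\eps$, and comparison of energies with $\eps h$ gives $\|Df_\eps\|_{L^2}\le C\eps$.

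Now $DF(Df_\eps)=b_\eps Df_\eps$, where the scalar function $b_\eps$ tends to $1$ boundedly and in measure. So every weak limit of $f_\eps/\eps$ solves the linear problem, and hence equals $h$. For $p=2/(1-\beta)$, the gradient $Dh$ is not in $L^p$ near the origin. Thus $\|Df_\eps\|_{L^p(S\cap B_{1/4})}/\eps\to\infty$, and the folded graphs have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(2)]
Take $m_1=3$ and $m_2=1$, so that $Q=8$ and \eqref{eq:super} holds. Let $f$ be the minimiser with data $\varphi_a$ on the arc.

Let $f_*$ be a limit of $\rho^{-1}f(\rho\,\cdot)$ along some sequence $\rho\to0$. By Lemma \ref{lem:grad}, the gradients converge away from the origin. So $f_*$ satisfies \eqref{eq:weighted}, and its folded graph is a tangent cone at the origin. Along each ray, the continuous function $f_*/r$ then takes only finitely many values, so $f_*$ is homogeneous of degree one.

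A homogeneous degree one solution of the minimal surface equation in a planar sector is linear. The boundary conditions and continuity therefore give $f_*=\varphi_b$ for some $b\ge0$. The right-hand side of \eqref{eq:flux}, with $b$ in place of $a$, vanishes only for $b=0$. So the unique tangent cone is the horizontal plane with multiplicity $8$.

Now fix $1<\sigma<\beta<\frac32$, and put $g=r^\beta\phi_\sigma$. We claim that $cg$ is a subsolution in $S\cap B_1$ for small $c>0$. In each sector,
\[
\Delta g=(\beta^2-\sigma^2)r^{\beta-2}\phi_\sigma,\qquad |D^2g(Dg,Dg)|\le Cr^{\beta-2}\phi_\sigma .
\]
Near $\{\theta=0\}$, the second bound holds because $g$ is odd in $\theta$. So the minimal surface operator is non-negative on $cg$ when $c$ is small.

On $\{\theta=2\omega\}$ the flux vanishes. On $\{\theta=\omega\}$, the quantity $m\,\del_\theta g$ is positive on both sides, and its value from $S_2$ is $\tan^2(\sigma\omega)/3>1$ times its value from $S_1$. This strict inequality persists for the nonlinear fluxes of $cg$ when $c$ is small. The claim follows.

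Decreasing $c$, we also have $cg\le\varphi_a$ on the arc. Hence $f\ge c\,r^\beta\phi_\sigma$. Since $\beta>1$ can be taken arbitrarily close to $1$, the proof is complete.
\end{proof}

\begin{thebibliography}{OAI26b}

\bibitem[AM07]{AM07} E.~Acerbi and G.~Mingione, \emph{Gradient estimates for a class of parabolic systems}, Duke Math. J. 136 (2007).

\bibitem[All72]{All72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem[Alm00]{Alm00} F.~J. Almgren, Jr., \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem[BMW25]{BMW25} S.~Becker-Kahn, P.~Minter and N.~Wickramasekera, \emph{On the nature of stationary integral varifolds near multiplicity 2 planes}, arXiv preprint, July 2025.

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem[BFK98]{BFK98} D.~Burago, S.~Ferleger and A.~Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998).

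\bibitem[CP98]{CP98} L.~A. Caffarelli and I.~Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998).

\bibitem[CKV86]{CKV86} M.~Chipot, D.~Kinderlehrer and G.~Vergara-Caffarelli, \emph{Smoothness of linear laminates}, Arch. Rational Mech. Anal. 96 (1986).

\bibitem[DLS11]{DLS11} C.~De~Lellis and E.~Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).

\bibitem[Giu03]{Giu03} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem[GS92]{GS92} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem[Kel75]{Kel75} R.~B. Kellogg, \emph{On the Poisson equation with intersecting interfaces}, Applicable Anal. 4 (1974/75).

\bibitem[KMW26]{KMW26} B.~Krummel, P.~Minter and N.~Wickramasekera, \emph{A branch set stratification for stationary varifolds with epsilon-regularity}, arXiv:2606.01511.

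\bibitem[Lee26]{Lee26} S.~Lee, \emph{Interior regularity for Dir-stationary multi-valued maps}, arXiv:2612.14962.

\bibitem[Luc26a]{Luc26a} M.~Luchese, \emph{Perturbative Schauder estimates for $Q$-valued quasilinear elliptic systems and a sharp dimension bound for branch sets of stationary graphs}, arXiv:2609.12950.

\bibitem[Luc26b]{Luc26b} M.~Luchese, \emph{$C^{1,\alpha}$ regularity of $W^{2,2}$ $Q$-valued maps with small Laplacian}, arXiv:2611.17317.

\bibitem[MX26]{MX26} P.~Minter and Z.~Xiao, \emph{An optimal regularity theory for immersed stable minimal hypersurfaces with small singular set}, arXiv:2605.05041.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds}, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint, October 2026, github.com/openai/math.

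\bibitem[Sim97]{Sim97} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

\bibitem[Sin78]{Sin78} Ya.~G. Sinai, \emph{Billiard trajectories in a polyhedral angle}, Russian Math. Surveys 33 (1978).

\bibitem[Sta26]{Sta26} S.~Stanbury, \emph{Regularity of $Q$-valued $C^1$ harmonic functions with applications to stable minimal hypersurfaces}, arXiv:2611.14409.

\end{thebibliography}

\end{document}
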